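# Uniform boundary observability for periodic wave equations at high frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Dirichlet wave equations with smooth $\varepsilon$-periodic coefficients in dimension $d\ge2$, for initial data whose spectrum lies above a cutoff. Boundary observability, with constants independent of $\varepsilon$ and of the domain, holds above some cutoff if and only if the geodesic flow of the medium has a Lipschitz conserved momentum. In the plane it holds for every medium close to a constant one, with cutoff $\varepsilon^{-2-\sigma}$ for any $\sigma>0$, and the exponent $2$ is sharp. For $d\ge3$ it fails above every cutoff for an open set of media accumulating at the identity. In the plane, the reverse inequality is uniform only for flat media. The proofs combine KAM tori with a Rellich identity for pseudodifferential multipliers.

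## 1. Introduction

Let $d\ge2$ and $0<\varepsilon\le1$. Let $\Omega$ be a smooth domain contained in the unit ball $B_1\subset\mathbb R^d$. We consider
$$(\partial_t^2+\mathcal L_\varepsilon)u_\varepsilon=0\ \text{ in }\Omega,\qquad u_\varepsilon|_{\partial\Omega}=0,\qquad \mathcal L_\varepsilon=-\operatorname{div}(A(x/\varepsilon)\nabla),\tag{1.1}$$
where $A$ is smooth, real, symmetric, positive definite and $\mathbb Z^d$-periodic. The energy
$$E_\varepsilon=\frac12\int_\Omega\big(|\partial_tu_\varepsilon|^2+A(x/\varepsilon)\nabla u_\varepsilon\cdot\overline{\nabla u_\varepsilon}\big)\,dx$$
is conserved. The control theory of Lions [Li] rests on the two inequalities
$$E_\varepsilon\le C\int_0^T\!\!\int_{\partial\Omega}|\nabla u_\varepsilon|^2\,d\sigma\,dt,\tag{O}$$
$$\int_0^T\!\!\int_{\partial\Omega}|\nabla u_\varepsilon|^2\,d\sigma\,dt\le CE_\varepsilon .\tag{O$'$}$$

In general they are not uniform in $\varepsilon$ on the whole spectrum [ABR]. For $d=1$, uniformity is recovered on a low band $\lambda\le\delta\varepsilon^{-2}$ and on a high band $\lambda\ge\varepsilon^{-2-\sigma}$ [Ca, CZ]. For $d\ge2$, the results known to us concern the low band. Huang and Zhuge [HZ, Remark 2.2] note that their spectral reduction also applies to the high band, but they prove no estimate there. This paper treats the high band.

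We say that an inequality holds *above $N$* if it holds whenever both initial data are finite combinations of Dirichlet eigenfunctions of $\mathcal L_\varepsilon$ with eigenvalues at least $N$. By duality, a uniform estimate (O) above $N$ gives uniformly bounded boundary controls for that part of the spectrum.

The answer depends on the geodesics of the metric $A^{-1}$ on $\mathbb R^d$. Put
$$p(y,\xi)=A(y)\xi\cdot\xi,\qquad \Sigma=\{p=1\}\subset\mathbb T^d\times\mathbb R^d,\qquad X=\tfrac12H_p,\qquad v=A(y)\xi .$$
Thus $X$ generates the geodesic flow, and $v$ is the velocity. A *conserved momentum* is a Lipschitz map $J:\Sigma\to\mathbb R^d$ such that, for some Lipschitz $b:\Sigma\to\mathbb R$,
$$XJ=0,\qquad v\cdot J+Xb\ge1\qquad\text{a.e. on }\Sigma.\tag{1.2}$$
For constant $A$ one can take $J=\xi$.

**Theorem 1.1.** *The following statements are equivalent.*

(i) *There are $T,C$ such that, for every $\Omega$ and $\varepsilon$, (O) holds above some $N(\Omega,\varepsilon)$.*

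(ii) *The medium has a conserved momentum.*

(iii) *There are $T,C$ such that, for every $\Omega$ and $\varepsilon$, (O) holds above $N_0(\Omega)\varepsilon^{-l}$, where $l$ depends only on $d$.*

In the plane the cutoff can be lowered to the critical exponent. A *linear chart* of frequency $\omega\in\mathbb R^2$ is a smooth diffeomorphism $\Phi$ of $\mathbb R^2$, with $\Phi(\theta)-\theta$ periodic, such that all curves $t\mapsto\Phi(\theta+t\omega)$ are unit speed geodesics. Consider the condition

**(K)** The directions $\omega/|\omega|$ of linear charts form a subset of the circle of positive outer measure.

**Theorem 1.2.** *Let $d=2$ and assume (K). There are $T,C$, depending only on $A$, such that for every $\sigma>0$, every $\Omega$ and every $\varepsilon$, (O) holds above $N_0(\Omega,\sigma)\,\varepsilon^{-2-\sigma}$.*

*Condition (K) holds whenever $\|A-A_0\|_{C^{k_0}}\le\eta(A_0)$, where $A_0$ is a constant positive matrix, $\eta(A_0)>0$, and $k_0$ is an absolute constant.*

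The last assertion is the KAM theorem [Pö]. Under this smallness condition, the flow of $p/2$ has smooth invariant tori, $C^1$-close to the flat ones, on which it is smoothly conjugate to a translation, for a set of frequencies of positive measure. Projecting these tori to the base and rescaling time gives linear charts. Remark 5.1 shows that $\sigma=0$ is impossible for generic $A$.

Theorem 1.2 has no analogue in higher dimensions.

**Theorem 1.3.** *Let $d\ge3$. There is an open set of matrices $A$, whose closure in $C^\infty$ contains the identity, with the following property. For every $\Omega$ and all small $\varepsilon$, there are no $T,C,N$ for which (O) holds above $N$.*

The reverse inequality is much more rigid.

**Theorem 1.4.** *Let $d=2$ and fix $\Omega$. Suppose there are $T,C$ such that, for all small $\varepsilon$, (O$'$) holds above some $N_\varepsilon$. Then the metric $A^{-1}$ is flat. In particular, if $A=a(y)I$, then $a$ is constant.*

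Hence, among smooth isotropic planar media, only the homogeneous ones satisfy both inequalities of Lions uniformly on the whole spectrum.

The implication (i)⇒(ii) uses domains that depend on $\vareps$. We do not claim that (ii) is necessary for a single fixed domain. We also do not address the conjecture of Lin and Shen [LS] on the low band.

### Techniques in the proofs

*A conserved multiplier.* A ray crosses about $1/\varepsilon$ periods during the observation. At the frequencies of Theorem 1.2 this is far beyond the Ehrenfest time, so we do not propagate wave packets. Instead we replace Rellich's multiplier $y\cdot\xi$ by $y\cdot j+b$, where the quantization of $j$ almost commutes with the operator.

*The boundary term.* The multiplier is nonlocal and its higher derivatives are large. Theorem 4.1 shows that the boundary term is nevertheless controlled by the Lipschitz norm of the symbol in $\xi$. All errors involving the interior norm are of arbitrarily high order.

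*Averaging over tori.* An invariant torus and its time reversal divide the three-dimensional manifold $\Sigma$ into two invariant parts. The sign that distinguishes them can be smoothed at a small scale $\rho$ and quantized to all orders. Its Lipschitz norm is of order $\rho^{-1}$. Averaging over $\rho^{-1}$ separated tori makes this norm bounded.

### Literature

For fixed coefficients, observability is governed by the geometric control condition [BLR]. On the low band, Lebeau [Le] treated interior observation. Boundary observability was proved up to $\varepsilon^{-1/2}$ by Lin and Shen [LS], up to $\varepsilon^{-1}$ by Geng, Wang and Wang [GWW], and up to $\varepsilon^{-4/3}$ by Huang and Zhuge [HZ].

Several ingredients are adapted from earlier work. The passage from resolvent estimates to observability follows [BZ, Mi]. Division of symbols at a boundary is classical; see [GL]. Quantum normal forms near KAM tori appear in [CdV, Po], and the relation between these tori and ballistic motion is studied in [AK]. The duality between chains with summable jumps and Lipschitz Lyapunov functions is developed in [FP]. The example in Theorem 1.3 uses Arnold's mechanism [Ar] in the variational form of Bessi [Be].

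### Notation

We write $L=1/\varepsilon$, $y=x/\varepsilon$, $D=\Omega/\varepsilon\subset B_L$ and $P=h^2\mathcal L_1$. Since $L\ge1$, the boundary $\partial D$ has an atlas whose bounds are independent of $L$. The spaces $H^s_h$ are the semiclassical Sobolev spaces.

Let $\rho=h^\delta$, with $0<\delta\le1/10$. The class $S$ consists of the symbols satisfying
$$|\partial^\alpha a(y,\xi)|\le C_{\alpha,k}\,\rho^{-|\alpha|}\langle\xi\rangle^{-k}\qquad\text{for all }\alpha,k .$$
Op is the semiclassical Weyl quantization. We use the following standard facts [Zw].

* **(F1)** Products have Moyal expansions. In particular, the symbol of $\frac i{2h}[P,\operatorname{Op}(a)]$ lies in $Xa+h\rho^{-3}S$.
* **(F2)** $\|\operatorname{Op}(a)\|\le C_d\sum_{|\alpha|\le k_d}h^{|\alpha|/2}\sup|\partial^\alpha a|$. If $0\le a\in S$, then $\operatorname{Op}(a)\ge-Ch\rho^{-2}$.
* **(F3)** Conjugation by a unitary change of variables, or by $e^{i\psi/h}$ with $\psi$ real, preserves $\operatorname{Op}(S)$ when the derivatives of these maps are periodic. The new symbol has a local asymptotic expansion. Modulo $h\rho^{-3}S$, it is given by the associated canonical transformation.

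### Outline of the paper

Section 2 reduces (O) to a resolvent estimate. Section 3 proves (ii)⇒(iii) and Theorem 1.2, using the boundary estimate of Section 4. Section 5 proves (i)⇒(ii) and Theorems 1.3 and 1.4. The implication (iii)⇒(i) is trivial. The appendix contains two technical lemmas.

## 2. Reduction to a resolvent estimate

**Lemma 2.1.** *Let $C_0,s_0\ge1$. Suppose that for all $s\ge s_0$ and $w\in H^2\cap H^1_0(\Omega)$,*
$$s^2\|w\|^2\le C_0\big(\|(\mathcal L_\varepsilon-s^2)w\|^2+\|\nabla w\|_{L^2(\partial\Omega)}^2\big).\tag{2.1}$$
*Then (O) holds above $4s_0^2$, with $T$ and $C$ depending only on $C_0$.*

*Proof.* If $w$ has spectrum above $4s_0^2$, then (2.1) also holds for $|s|\le s_0$, by the spectral theorem.

Let $u$ be a solution with such data and energy $E$. Then $\|u\|^2+\|u_t\|^2\le3E$. Fix a real function $0\ne\chi_0\in C_c^\infty(0,1)$ and put $\chi(t)=\chi_0(t/T)$, with $T\ge1$. Apply (2.1) to the time Fourier transform of $\chi u$. Plancherel's theorem gives
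$$\int\|\partial_t(\chi u)\|^2dt\le C_0\int\|2\chi'u_t+\chi''u\|^2dt+C_0\int\chi^2\|\nabla u\|^2_{L^2(\partial\Omega)}dt .$$
The first integral on the right is $O(E)$. Testing (1.1) against $\chi^2u$ gives $\int\chi^2\|u_t\|^2dt=E\int\chi^2dt+O(E)$. The left side is therefore $TE\|\chi_0\|^2+O(E)$, and it suffices to take $T$ large. ∎

With $h=1/(\varepsilon s)$, estimate (2.1) is equivalent to
$$\|u\|^2\le C_0\big(L^2h^{-2}\|(P-1)u\|^2+L\|h\nabla u\|^2_{L^2(\partial D)}\big),\qquad u\in H^2\cap H^1_0(D).\tag{2.2}$$

## 3. Uniform bounds above a spectral cutoff

### 3.1. The Rellich identity

For $u\in H^2\cap H_0^1(D)$, set $f=(P-1)u$ in $D$ and $\varphi=h\,\nu\cdot A\nabla u$ on $\partial D$. Extend $u$ and $f$ by zero. On $\mathbb R^d$ we then have
$$F:=(P-1)u=f+h\varphi\,d\sigma,\qquad \|F\|_{H_h^{-1}}\le\|f\|+Ch^{1/2}\|\varphi\|.\tag{3.1}$$
The bound follows from the trace inequality, and $C$ is independent of $L$.

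**Definition 3.1.** An *approximate momentum*, with constant $M$ and defect $h^\kappa$, consists of real symbols $j=(j_1,\dots,j_d)$ and $b$ in $S$, periodic in $y$, such that for small $h$:

(a) $|j|+|b|+|\nabla_\xi j|+|\nabla_\xi b|\le M$ everywhere;

(b) $v\cdot j+Xb\ge1/M$ on $\mathcal U=\{|p-1|\le\rho\}$;

(c) the symbol $e$ of $\frac i{2h}[P,\operatorname{Op}(j)]$ satisfies $|\partial^\alpha e|\le C_\alpha h^\kappa\rho^{-|\alpha|}$ on $\mathcal U$.

**Proposition 3.2.** *Let $m\ge1$ be an integer, let $\delta=\delta(d,m)$ be given by Theorem 4.1, and let $0<\kappa\le m$. Suppose there is an approximate momentum with constant $M$ and defect $h^\kappa$. Then (O) holds above $N_0\varepsilon^{-2-4/\kappa}$. The constants $T,C$ depend only on $A$ and $M$, and $N_0$ is independent of $\varepsilon$.*

*Proof.* By Lemma 2.1, it suffices to prove (2.2) when $h\le h_0$ and $L\le h^{-\kappa/2}$, with $h_0$ independent of $L$ and $C_0=C_0(A,M)$. Put $G=\operatorname{Op}(y\cdot j+b)$ and
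$$I=\Big\langle\frac i{2h}[P,G]u,u\Big\rangle=-h^{-1}\operatorname{Im}\langle Gu,F\rangle .$$
Both $u$ and $F$ are supported in the convex set $\overline{B_L}$, so only the values of Weyl symbols over this set matter. We may therefore replace the factor $y$ by a function $Y(y)$ that equals $y$ there, satisfies $|Y|\le2L$, and has uniformly bounded derivatives.

Apply (F2) and Theorem 4.1 to a constant multiple of $L^{-1}(Y\cdot j+b)$. This gives
$$|I|\le C(A,M)\,L\big(h^{-1}\|f\|\|u\|+\|\varphi\|^2+h^{-2}\|f\|^2+h^m\|u\|^2\big).\tag{3.2}$$

We now bound $I$ from below. The operator $\operatorname{Op}(y\cdot j)$ is exactly the symmetrized product of $y$ and $\operatorname{Op}(j)$. Hence $\frac i{2h}[P,G]$ has symbol $w+y\cdot e$, where
$$w\in v\cdot j+Xb+h\rho^{-3}S,\qquad e\in\rho^{-1}S .$$
Choose $0\le\vartheta\in S$ supported in $\mathcal U$, with $\vartheta=1$ on $\{|p-1|\le\rho/2\}$. Write
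$$w+Y\cdot e-\frac1{2M}=a_1+a_2,\qquad a_1=\vartheta\Big(w+Y\cdot e-\frac1{2M}\Big).$$
Since $Lh^\kappa\to0$, conditions (b) and (c) give $0\le a_1\in\rho^{-1}S$. Thus $\operatorname{Op}(a_1)\ge-Ch\rho^{-3}$.

The symbol $a_2$ satisfies $\partial^\alpha a_2=O(L\rho^{-1-|\alpha|})$. On its support, $|p-1|\ge c\rho\langle\xi\rangle^2$. We divide repeatedly by $(p-1)^2$, gaining a factor $h\rho^{-3}$ at each step, and obtain
$$\operatorname{Op}(a_2)=(P-1)\operatorname{Op}(r)(P-1)+O_{L^2\to L^2}(Lh^m),\qquad \partial^\alpha r=O(L\rho^{-3-|\alpha|}\langle\xi\rangle^{-4}).$$
By (3.1), it follows that
$$I\ge\Big(\frac1{2M}-Ch\rho^{-3}-CLh^m\Big)\|u\|^2-CL\rho^{-3}\big(\|f\|^2+h\|\varphi\|^2\big).\tag{3.3}$$
Every constant in (3.3) that depends on $\Omega$, or on higher seminorms, is accompanied by a positive power of $h$ when compared with (2.2). Combining (3.2) and (3.3) therefore proves (2.2) for small $h$. ∎

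### 3.2. Lipschitz momenta

*Proof of (ii)⇒(iii).* Take $m=1$. Extend $J$ and $b$ to be homogeneous of degree zero in $\xi$. Multiply them by $\beta(p)$, where $\beta\in C_c^\infty(1/2,2)$ equals $1$ near $1$. We still have $XJ=0$, and $v\cdot J+Xb\ge\sqrt p$ near $\Sigma$.

Convolve both functions with a nonnegative mollifier $k_\rho$ of width $\rho$ in $z=(y,\xi)$. For a Lipschitz function $g$,
$$X(k_\rho*g)(z)-k_\rho*(Xg)(z)=\int k_\rho(z-z')\,\big(X(z)-X(z')\big)\cdot\nabla g(z')\,dz' .$$
For $g=J$ or $g=b$, the right side lies in $\rho S$. Together with (F1), this shows that the mollified functions form an approximate momentum with defect $\rho=h^\delta$. Its constant $M$ depends only on $J$ and $b$. Proposition 3.2 gives (iii) with $l=2+4/\delta(d,1)$. ∎

### 3.3. Momenta from invariant tori

Theorem 1.2 follows from Proposition 3.2 and the next result, applied with $\kappa=m\ge4/\sigma$.

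**Proposition 3.3.** *Let $d=2$ and assume (K). There is $M=M(A)$ such that, for every $m$ and every $\delta\le1/10$, an approximate momentum with constant $M$ and defect $h^m$ exists.*

*Proof.* **Step 1: a uniform family of charts.** Choose one chart for each direction in (K). Almost every direction satisfies
$$|\omega\cdot k|\ge\gamma|k|^{-2}\qquad(0\ne k\in\mathbb Z^2)\tag{3.4}$$
for some $\gamma>0$. Outer measure is continuous along increasing unions. We can therefore choose $c_0,\gamma>0$ and then $M_1,M_2,\dots$ so that each of the following sets $F_n$ has outer measure greater than $c_0$. The set $F_n$ consists of the directions whose charts satisfy (3.4) and
$$\|\Phi-\mathrm{id}\|_{C^i}+\|\Phi^{-1}-\mathrm{id}\|_{C^i}\le M_i\qquad(i\le n).$$
The set $\bigcap_n\overline{F_n}$ has measure at least $c_0$. By the Arzelà–Ascoli theorem, each of its directions has a chart satisfying all these bounds.

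Take a maximal $\rho$-separated subset of these directions, and let $\mathcal C$ be the corresponding set of frequencies. Then $\#\mathcal C\ge c/\rho$ and $|\omega|\simeq1$ on $\mathcal C$. All estimates below are uniform in $\omega\in\mathcal C$.

**Step 2: adapted coordinates.** Put $\theta=\Phi^{-1}(y)$. In these coordinates the constant vector field $\omega$ is a unit geodesic field. Its metric dual $\alpha$ therefore satisfies $\iota_\omega d\alpha=0$. In dimension two this forces $d\alpha=0$, so $\alpha=d\psi$ with $\nabla\psi$ periodic.

Write the covector as $\nabla\psi+\zeta$. The coordinates $(\theta,\zeta)$ are canonical, and
$$p=1+2\omega\cdot\zeta+B(\theta)\zeta\cdot\zeta,\qquad B>0 .$$
Let $U$ be the unitary change of variables followed by multiplication by $e^{-i\psi/h}$. The Weyl symbol of $UPU^{-1}$ is
$$\tilde p=1+2\omega\cdot\zeta+B(\theta)\zeta\cdot\zeta+h^2b_0(\theta),$$
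with $b_0$ real and periodic.

Let $\Gamma=\{\zeta=0\}$, and let $-\Gamma$ be its image under $\xi\mapsto-\xi$. Define
$$\tau_\omega=p^{-1/2}\,\omega^\perp\cdot X\theta=p^{-1/2}\,\omega^\perp\cdot B\zeta .$$
This function is odd and homogeneous of degree zero in $\xi$. On $\Sigma$, its modulus is comparable to the distance to $\Gamma\cup-\Gamma$. We claim that at every point $(y,\xi)$,
$$\#\{\omega\in\mathcal C:|\tau_\omega(y,\xi)|\le t\}\le Ct/\rho\qquad(t\ge\rho).\tag{3.5}$$

We may assume $t$ small. Suppose that $\omega$ and $\omega'$ belong to this set. Then the geodesic through $y$ in the chart of $\omega'$, suitably oriented, starts with $|\zeta|\le Ct$ in the coordinates of $\omega$. Hamilton's equations give
$$\dot\zeta=O(|\zeta|^2),\qquad\dot\theta=\omega+O(|\zeta|).$$
So at time $s=c/t$ the displacement of this geodesic is $s\omega+O(1)$. The displacement also equals $\pm s\omega'+O(1)$. Hence $|\omega\mp\omega'|\le Ct$, which proves (3.5).

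**Step 3: a formal conserved sign.** Let $\{\cdot,\cdot\}_h$ be $i/h$ times the Moyal commutator. Consider homogeneous polynomials in $(\zeta,h)$ with smooth periodic coefficients. The bracket of two such polynomials, of degrees $k$ and $k'$, has degree $k+k'-1$. Moreover,
$$\{W_k,2\omega\cdot\zeta\}_h=-2\omega\cdot\partial_\theta W_k .$$
By (3.4), the operator $\omega\cdot\partial_\theta$ is invertible on smooth functions of mean zero. Induction on the degree therefore produces a real formal series $W=W_2+W_3+\cdots$ such that
$$Z=e^{\operatorname{ad}W}\tilde p\quad\text{is independent of }\theta,\qquad \operatorname{ad}W=\{W,\cdot\}_h .$$

Now put $\zeta=\rho\hat\zeta$ and $h=\rho\hat h$. We work with formal series in $(\rho,\hat h)$ whose coefficients are smooth functions of $(\theta,\hat\zeta)$. The derivation $\operatorname{ad}W=\rho^{-1}\{W,\cdot\}_{\hat h}$ is divisible by $\rho$. Its exponential is thus a well-defined automorphism of the bracket.

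Fix a smooth odd function $\chi$ that equals the sign function outside $[-1,1]$. Since $Z$ commutes with functions of $\hat\zeta$, the series
$$e^{-\operatorname{ad}W}\chi(\omega^\perp\cdot\hat\zeta)$$
commutes with $\tilde p$. Let $s_K$ be its truncation at total degree $K$, where $K\ge m/\delta$. It has the following properties.

* It equals $\operatorname{sgn}(\omega^\perp\cdot\hat\zeta)$ where $|\omega^\perp\cdot\hat\zeta|>1$, because its correction terms involve derivatives of $\chi$.
* On bounded sets of $\hat\zeta$, it equals $\chi(\omega^\perp\cdot\hat\zeta)+O(\rho)$.
* On such sets, the Moyal expansion of $\{\tilde p,s_K\}_h$ is $O(\rho^K)$.

The last two statements also hold for all derivatives in $(\theta,\hat\zeta)$. They use $\hat h\le\rho$.

**Step 4: a global operator.** Let $s^0=\chi(\tau_\omega/\rho)\beta(p)$, with $\beta$ as in §3.2. Let $\tilde s^0$ be the symbol of $U\operatorname{Op}(s^0)U^{-1}$. Choose a large constant $R$ and a cutoff $\vartheta$ that equals $1$ on $|\hat\zeta|\le R$ and is supported in $|\hat\zeta|\le2R$. Define a real periodic symbol $k$ by
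$$\operatorname{Op}(k)=U^{-1}\operatorname{Op}\big(\vartheta(\hat\zeta)(s_K-\tilde s^0)\big)U,$$
and set
$$s_\omega(y,\xi)=s^0(y,\xi)+k(y,\xi)-k(y,-\xi).$$
By (F3), $s_\omega\in S$. It is odd in $\xi$.

We examine the commutator of $P$ and $\operatorname{Op}(s_\omega)$ on $\{|p-1|\le2\rho\}$.

* Where $|\hat\zeta|<R$, the conjugated symbol of $\operatorname{Op}(s_\omega)$ equals $s_K$ modulo $O(h^\infty)$. Step 3 applies there.
* The reflection of this region under $\xi\mapsto-\xi$ is treated by complex conjugation, since $P$ is real.
* Where $R/2\le|\hat\zeta|\le2R$, we have $\omega\cdot\hat\zeta=O(1)$. Hence $\hat\zeta=t\omega^\perp+O(1)$ with $|t|\ge cR$. For large $R$, both $s_K$ and $\tilde s^0$ equal $\operatorname{sgn}t$ there, modulo $O(h^\infty)$. The same applies to the reflected region.
* In the remaining region $|\tau_\omega|>\rho$. So $s_\omega$ is locally constant there, modulo $O(h^\infty)$.

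Thus $s_\omega$ satisfies condition (c) with defect $\rho^K\le h^m$. In particular, $Xs_\omega=o(1)$ on $\mathcal U$, by (F1). For small $h$, the construction also gives
$$|s_\omega|\le C,\qquad|\nabla_\xi s_\omega|\le C+C\rho^{-1}\mathbf 1_{\{|\tau_\omega|\le C\rho\}},\qquad \tau_\omega s_\omega=|\tau_\omega|+o(1)\ \text{ on }\mathcal U.\tag{3.6}$$
Here $C$ is independent of $K$ and $\delta$.

**Step 5: averaging.** Write $\omega^\perp\cdot\Phi^{-1}(y)=\omega^\perp\cdot y+b_\omega(y)$, so that $b_\omega$ is periodic. Set
$$j=\frac1{\#\mathcal C}\sum_{\omega\in\mathcal C}\omega^\perp s_\omega,\qquad b=\frac1{\#\mathcal C}\sum_{\omega\in\mathcal C}b_\omega s_\omega .$$
Condition (c) is inherited from the $s_\omega$. By (3.5), only boundedly many of the indicator functions in (3.6) are nonzero at any point. Since $\#\mathcal C\ge c/\rho$, condition (a) follows. Finally, on $\mathcal U$,
$$v\cdot j+Xb=\frac1{\#\mathcal C}\sum_{\omega}\big(\sqrt p\,\tau_\omega s_\omega+b_\omega Xs_\omega\big)=\frac1{\#\mathcal C}\sum_\omega|\tau_\omega|+o(1).$$
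Apply (3.5) with a small fixed $t$. At least half of the terms in the last sum exceed $t$, which proves (b). ∎

## 4. A boundary estimate for pseudodifferential multipliers

**Theorem 4.1.** *For each integer $m\ge1$ there is $\delta=\delta(d,m)\in(0,1/10]$ with the following property. Let $a\in S$ be real, with $|a|+|\nabla_\xi a|\le1$. Let $u,f,\varphi$ be as in (3.1). Then, for $h\le h_0$,*
$$\Big|\operatorname{Im}\int_{\partial D}\operatorname{Op}(a)u\;\overline\varphi\,d\sigma\Big|\le C_A\|\varphi\|^2+h^{-2}\|f\|^2+h^m\|u\|^2.\tag{4.1}$$
*The constant $C_A$ depends only on $A$. The number $h_0$ depends on $A$, $\Omega$, $m$ and the seminorms of $a$, but not on $L$.*

*Proof.* We use the ordinary semiclassical calculus, in which each estimate involves finitely many derivatives of $a$. We write $O_*(h^k)$ for $O(h^k\rho^{-n})$, where $n$ depends only on $d$ and $m$. At the end we choose $\delta$ so that $n\delta<1/4$ for all the exponents $n$ that occur. Note that $\|u\|_{H^1_h}\le C(\|u\|+\|f\|)$.

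**Step 1: localization.** Choose real cutoffs $\chi_i,\chi_i',\chi_i''$ supported in boundary charts, with bounds and overlap independent of $L$. We require that $\sum\chi_i^2=1$ on $\partial D$, that $\chi_i'=1$ near $\operatorname{supp}\chi_i$, and that $\chi_i''=1$ near $\operatorname{supp}\chi_i'$.

The kernel of $\chi_i\operatorname{Op}(a)(1-\chi_i')$ is $O_*(h^{m+1})\langle y-y'\rangle^{-d-1}$. By Schur's test, these operators contribute $O_*(h^{m+1})\|u\|\|\varphi\|$ in total. It remains to study $G'=\chi_i'\operatorname{Op}(a)\chi_i'$. We drop the index $i$.

Use boundary normal coordinates $z=(z',z_d)$ for the metric $A^{-1}$, with $D=\{z_d>0\}$. Multiply functions by the square root of the Jacobian. Then
$$P-1=(hD_d)^2-R(z,hD'),\qquad (P-1)u=f+h\varphi\otimes\delta(z_d).$$
Here $R$ is a tangential differential operator with real principal symbol $r\le1$. We extend it outside the chart with the same properties. The new $\varphi$ is $-h\partial_du|_{z_d=0^+}$. The boundary pairing is unchanged, and the weighted $L^2$ norms of the old and new $\varphi$ are comparable, with constants depending only on $A$.

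**Step 2: division.** We now use left quantization and the class $\mathcal T$ of Lemma A.1. The symbol of $G'$ is $g+hg'$. Here $g$ is the real symbol $\chi'^2a$ in the new coordinates, and each seminorm of $g'\in\mathcal T$ is $O_*(1)$. Since $\partial_{\xi_d}$ differentiates along a unit covector, $|g|+|\partial_{\xi_d}g|\le C_A$.

Lemma A.1 gives
$$g=g_0+g_1\xi_d+(\xi_d^2-r)q,\qquad|g_1|\le C_A,$$
with $g_0,g_1,q$ real. The composition of the operator with symbol $q$ and $P-1$ has symbol $(\xi_d^2-r)q$ modulo $h\mathcal T$. We may therefore divide the remainder again. After $m+1$ steps we obtain
$$G'=G_0+G_1hD_d+Q(P-1)+O_*(h^{m+1})_{L^2\to H^1_h}.\tag{4.2}$$
The operators $G_0$ and $G_1$ are tangential. The symbol of $Q$ is $q+hq^{(1)}+\dots+h^mq^{(m)}$, and every $q^{(k)}$ has the form described in Lemma A.1.

**Step 3: evaluation from the exterior.** Apply (4.2) to $\chi''u$ and multiply by $\chi$. The first two terms vanish for $z_d<0$, because $u$ does. Since $G'u$ is smooth, we may compute its trace from that side.

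By disjointness of supports, $\chi Q[P,\chi'']$ is $O_*(h^{m+1})$ on $H_h^1$. The trace of $Q\chi''f$ has norm $O_*(h^{-1/2})\|\chi''f\|$. The remaining term is
$$T\chi''\varphi:=Q\big(h\chi''\varphi\otimes\delta(z_d)\big)\big|_{z_d=0^-}.$$
To compute $T$, write $q=-g_1\xi_d/(1+\xi_d^2)+q'$, where $q'$ is real and integrable in $\xi_d$. We use the identity
$$\frac1{2\pi}\int e^{it\xi}\frac{\xi}{1+\xi^2}\,d\xi=\frac i2\operatorname{sgn}(t)\,e^{-|t|}.$$
It shows that, modulo $O_*(h)$ on $L^2$, $T$ is the tangential operator with symbol
$$\frac i2g_1+\frac1{2\pi}\int q'\,d\xi_d .\tag{4.3}$$

The second term in (4.3) may be large, but it is real. Its contribution to $T-T^*$ is therefore $O_*(h)$. By (F2),
$$\|T-T^*\|\le C_A+O_*(h^{1/2}).$$
Commuting $\chi$ with $T$, we conclude that
$$|\operatorname{Im}\langle\chi T\chi''\varphi,\chi\varphi\rangle|\le C_A\|\chi\varphi\|^2+O_*(h^{1/2})\|\chi''\varphi\|^2 .$$

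**Step 4: summation.** Summing over the charts bounds the left side of (4.1) by
$$\big(C_A+O_*(h^{1/2})\big)\|\varphi\|^2+O_*(h^{-1/2})\|f\|\|\varphi\|+O_*(h^{m+1/2})\|u\|\|\varphi\| .$$
Our choice of $\delta$ and the Cauchy inequality give (4.1) for small $h$. ∎

## 5. Obstructions to uniform estimates

In the variables $y=x/\varepsilon$ and $t/\varepsilon$, the inequalities (O) and (O$'$) keep their form and their constant $C$. The domain becomes $D$, and the time becomes $TL$.

### 5.1. Necessity of a momentum

*Proof of (i)⇒(ii).* **Step 1: polygons.** We claim that, for some $c>0$, every geodesic polygon in $B_L$ of length greater than $TL$ has total turning angle at least $c$.

Suppose a polygon violates this. Subdivide its edges and perturb its vertices. We may then assume that all turning angles are nonzero, that the polygon passes through each vertex only once, and that time $TL$ is not a vertex.

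At a vertex with incoming velocity $v^-$ and outgoing velocity $v^+$, place a small closed ball having the vertex on its boundary. Choose it so that its exterior normal there, in the metric $A^{-1}$, points along $v^+-v^-$. Let $D$ be $B_L$ with these balls removed. For sufficiently small radii, the polygon is a billiard trajectory in $D$. Its grazing angles are half its turning angles. Lemma A.2 and (i) now give the lower bound, a contradiction if $c$ is small.

**Step 2: chains.** Lift $\Sigma$ to $\tilde\Sigma\subset\mathbb R^d\times\mathbb R^d$, with a periodic Riemannian distance. A *chain* is a finite sequence of orbit segments of $X$, possibly of length zero. Its *duration* is the sum of their lengths. Its *cost* is the sum of the distances from the end of each segment to the start of the next.

Let $L$ be large, and consider a chain $z(t)$ over $B_{L/2}$ with cost at most a small constant $c_1$. Fix a small $t_0$ below the injectivity radius. Join the base points of $z(kt_0)$, $k=0,1,\dots$, by shortest geodesics.

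By Gronwall's inequality, the initial and final covectors of the $k$th edge are within $C\epsilon_k$ of $z(kt_0)$ and $z((k+1)t_0)$. Here $\epsilon_k$ is the cost incurred between these times. Each edge has length at least $t_0/2$, and the total turning angle is at most $Cc_1<c$. By Step 1, the duration is at most $2TL+t_0$.

An arbitrary chain can be cut, at suitable jumps, into at most $1+\mathrm{cost}/c_1$ such chains. Hence every chain over $B_{L/2}$ satisfies
$$\text{duration}\le C_1L\,(1+\text{cost}).$$

**Step 3: an escape function.** For $z$ over $B_{L/2}$, let $G_L(z)$ be the supremum of
$$\text{duration}-C_1L\cdot\text{cost}$$
over all chains over $B_{L/2}$ that end at $z$. Then $0\le G_L\le C_1L$. Appending a jump shows that $G_L$ is $C_1L$-Lipschitz. Appending an orbit segment shows that $XG_L\ge1$ a.e.

Choose $0\le\chi\in C_c^\infty(B_{1/2})$ with integral one, and define the periodic functions
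$$b_L=L^{-d}\sum_{k\in\mathbb Z^d}\chi\Big(\frac{y+k}L\Big)G_L(y+k,\xi),\qquad J_L=-L^{-d-1}\sum_{k\in\mathbb Z^d}(\nabla\chi)\Big(\frac{y+k}L\Big)G_L(y+k,\xi).$$
The maps $J_L$ are uniformly bounded and uniformly Lipschitz. Differentiation gives
$$v\cdot J_L+Xb_L\ge L^{-d}\sum_k\chi\Big(\frac{y+k}L\Big)=1+o(1).$$

Next choose $\tilde\chi\in C_c^\infty(B_{1/2})$ with $\tilde\chi\ge|\nabla\chi|$. Since $XG_L\ge0$ and $X$ preserves the Liouville measure, integration by parts gives
$$\int_\Sigma|XJ_L|\le CL^{-d-1}\int_{\tilde\Sigma}\tilde\chi(y/L)\,XG_L+\frac CL\le\frac{C'}L .$$
A subsequence of $J_L$ therefore converges uniformly to a Lipschitz map $J$ with $XJ=0$. For one large $L$ in this subsequence, $v\cdot J+Xb_L\ge1/2$. Doubling $J$ and $b_L$ gives (1.2). ∎

### 5.2. Closed geodesics in higher dimensions

*Proof of Theorem 1.3.* It suffices to produce a closed geodesic in $\mathbb R^d$. For small $\varepsilon$, a lattice translate of it lies in $D$, and Lemma A.2 contradicts (O).

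**Step 1: the medium.** Write $y=(y',y_d)$. Take $A=n^{-2}I$, where
$$n(y)=1+\eta\,w(y_d)+\mu\,\beta(y_d)\,\Theta(y').$$
The functions $w,\beta,\Theta$ are smooth and periodic, take values in $[0,1]$, and satisfy the following conditions.

* The function $w$ is even, equals $1$ on $[-1/4,1/4]$, and vanishes at $1/2$.
* The function $\beta$ is even, equals $1$ on $[-a/2,a/2]$, and is supported in $[-a,a]+\mathbb Z$.
* The function $\Theta$ vanishes within distance $1/8$ of $\mathbb Z^{d-1}$. It equals $1$ at distance at least $1/4$ from $\mathbb Z^{d-1}$.

We choose $\eta$ small, then $a<\sqrt\eta/64$, and then $\mu$ small. In this way $A$ lies in any prescribed $C^\infty$ neighborhood of $I$.

Take a planar regular polygon in $\mathbb R^{d-1}$ with a large even number $K$ of sides, of large length $r$. Let $z_i$ be lattice points nearest to its vertices. Minimize $\sum_i\operatorname{dist}(y_i,y_{i+1})$, in the metric $n^2|dy|^2$, over all points
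$$y_i=(y_i',0),\qquad |y'_i-z_i|\le3/8 .$$
Let $\gamma_i$ be a shortest geodesic from $y_i$ to $y_{i+1}$, parametrized by Euclidean arclength.

**Step 2: the shape of the arcs.** Comparison with a path through the plane $y_d=1/2$ shows that $\gamma_i$ has metric length at most $|y_{i+1}-y_i|+3$. Consequently $\int_{\gamma_i}(n-1)\le3$, and $\gamma_i$ contains a point where $n<1+\eta/2$.

The planes $y_d\in\frac12\mathbb Z$ are fixed by isometric reflections, so they are totally geodesic. The arc $\gamma_i$ is not contained in any of them, so it can meet them only transversally. If it met one at an interior point, reflecting a subarc would give a shortest path with a corner. Thus the interior of $\gamma_i$ lies in $0<|y_d|<1/2$. After reflections, we may assume that the arcs lie alternately above and below $y_d=0$.

Outside the layer $|y_d|\le a$, the horizontal momentum $n\dot\gamma_i'$ is conserved. Follow $\gamma_i$ in either direction from a point where $n<1+\eta/2$. It enters the layer with
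$$|\dot\gamma_i'|\le\frac{1+\eta/2}{1+\eta},$$
and hence with vertical speed at least $\sqrt\eta/2$. Its Euclidean curvature inside the layer is $O_a(\mu)$. For small $\mu$, it therefore reaches $y_d=0$ within length $4a/\sqrt\eta<1/16$. So $\gamma_i$ meets the layer only in two end pieces, each of length less than $1/16$.

**Step 3: the constraints are inactive.** Suppose $|y_i'-z_i|=3/8$, and put $e=(z_i-y_i',0)$. Deform $\gamma_{i-1}\cup\gamma_i$ by adding $\phi e$. Here $\phi=1$ on the two end pieces at $y_i$, $\phi=0$ on the end pieces at $y_{i\pm1}$, and $\phi$ is affine in between.

On the pieces at $y_i$, the value of $\Theta$ changes from $1$ to $0$. This saves length at least $\mu a$.

On the two middle parts, $n$ depends only on $y_d$, and $\dot\phi=\pm1/(r+O(1))$. Their total length increases by at most
$$\int n\,\dot\phi\;e\cdot\dot\gamma+\frac Cr\le\frac{|y_{i+1}-2y_i+y_{i-1}|}r+\frac{C'}r\le C''\Big(\frac1K+\frac1r\Big).$$
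For large $K$ and $r$ this is less than $\mu a$, which contradicts minimality.

Thus every $y_i$ is interior to its disc. By the first variation formula, the horizontal velocities of adjacent arcs agree at $y_i$. The vertical velocities then agree as well, because the arcs alternate sides. The arcs form a closed geodesic.

**Step 4: stability.** Let $\mathcal K$ be the compact set of all closed geodesics obtained in this way, with a fixed alternation of sides. They cross the open discs transversally.

For small $\epsilon$, any closed curve within Fréchet distance $\epsilon$ of $\mathcal K$ meets the discs in cyclic order. Its length is therefore at least the minimum above. By Steps 2 and 3, equality holds only for members of $\mathcal K$.

By compactness and lower semicontinuity, curves at distance exactly $\epsilon$ from $\mathcal K$ are longer by a fixed amount. So for every sufficiently $C^0$-close smooth metric, a shortest curve in this closed neighborhood lies in its interior. Such a curve is a closed geodesic. ∎

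### 5.3. Rigidity of the reverse inequality

We use two known facts about Riemannian two-tori. First, for primitive $k\in\mathbb Z^2$, the shortest generating loops on the cylinder $\mathbb R^2/k\mathbb Z$ are simple, pairwise disjoint closed geodesics [Ba]. Second, if they cover the cylinder for every primitive $k$, then the metric is flat [In, Ho].

*Proof of Theorem 1.4.* Suppose the metric is not flat. Choose $k$ for which the shortest loops do not cover the cylinder. Choose a Euclidean unit vector $\nu\perp k$, with its sign fixed so that $\max_{\overline\Omega}\nu\cdot x\ne0$. We call $\nu\cdot y$ the height.

The union of the shortest loops is closed, and its complement contains an annular gap. Let $\gamma_0$ be the lower boundary of this gap. Let $\ell_0$ be its length and $a_0$ its maximal height. Fix a thin open collar $V$ of $\gamma_0$ inside the gap.

Let $\lambda(z)$ be the least length of a generating loop through $z$. This function is Lipschitz, and $\lambda>\ell_0$ on $\overline V\setminus\gamma_0$. For $a>a_0$ close to $a_0$, put
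$$\ell(a)=\min\{\lambda(z):z\in\overline V,\ \nu\cdot z=a\}.$$
Then $\ell(a)>\ell_0$, and $\ell(a)\to\ell_0$ as $a\downarrow a_0$. The minimizing loops converge to $\gamma_0$. Hence, for $a$ near $a_0$, all their points of height $a$ lie in $V$.

Moving a minimizing point shows that $\ell$ is locally Lipschitz. So $\ell'(a)$ exists and is positive for some such $a$. Take a minimizing point $z$ and a minimizing loop through it, with incoming and outgoing unit covectors $\xi^-$ and $\xi^+$. The first variation formula gives
$$\ell(a+\nu\cdot w)\le\lambda(z+w)\le\ell(a)+(\xi^--\xi^+)\cdot w+O(|w|^2).$$
Therefore $\xi^--\xi^+=\ell'(a)\nu$. This is the law of transversal reflection, from below, at the line of height $a$.

The loop does not meet this line at any other point $z'$. Otherwise it would also be a shortest loop through $z'$, and could not have a corner at $z$. Its lift is thus a periodic billiard trajectory in the half-plane $\{\nu\cdot y<a\}$, with one transversal reflection per period.

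Let $x_0$ maximize $\nu\cdot x$ on $\overline\Omega$. Since $\nu\cdot x_0\neq0$, there is a sequence $\varepsilon\to0$ with $\nu\cdot x_0/\varepsilon\in a+\nu\cdot\mathbb Z^2$. Along it, suitable lattice translates of $\Omega/\varepsilon$ converge locally smoothly to the half-plane.

Finitely many transversal reflections persist under this convergence. So, for any $Q$ and all sufficiently small $\varepsilon$ in the sequence, $D$ contains a billiard trajectory of length less than $TL$ with $Q$ reflections. Their grazing angles are bounded below independently of $Q$. By Lemma A.2, the constant in (O$'$) is at least $cQ$. This is a contradiction.

Finally, if $A=a(y)I$ is flat, then $\log a$ is harmonic and periodic, and hence constant. ∎

**Remark 5.1 (the exponent $2$).** Suppose $\mathcal L_1$ on $\mathbb T^d$ has a simple eigenvalue $\mu>N_0$, with real eigenfunction $\phi$. The equations
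$$(\mathcal L_1-\mu)\chi_i=e_i\cdot A\nabla\phi+\operatorname{div}(\phi Ae_i)$$
have periodic solutions, because their right sides are orthogonal to $\phi$. For $0\neq g\in C_c^\infty(\Omega)$, the function
$$w=g\,\phi(x/\varepsilon)+\varepsilon\sum_i\partial_ig\,\chi_i(x/\varepsilon)$$
satisfies $\|(\mathcal L_\varepsilon-\mu\varepsilon^{-2})w\|=O(1)$.

Let $u_\varepsilon$ have zero initial velocity, and let its initial value be the projection of $w$ above $N_0\varepsilon^{-2}$. Its energy is comparable to $\varepsilon^{-2}$. The difference $u_\varepsilon-\cos(\sqrt\mu\,t/\varepsilon)w$ has energy and source of size $O(1)$ on $[0,T]$. The classical Rellich identity bounds its boundary integral by $C/\varepsilon$, and $w$ vanishes near $\partial\Omega$. By density, (O) is not uniform above $N_0\varepsilon^{-2}$.

For generic $A$ all periodic eigenvalues are simple, by the usual splitting argument (see [Uh]). In that case no value of $N_0$ works.

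## Appendix A. Technical lemmas

Let $\mathcal T$ be the Fréchet space of symbols satisfying
$$|\partial^\alpha a(z,\xi)|\le C_{\alpha,k}\langle\xi'\rangle^{-k}\langle\xi_d\rangle^{-1}\qquad\text{for all }\alpha,k .$$
Let $r(z,\xi')\le1$ be a real quadratic polynomial in $\xi'$ whose coefficients have bounded derivatives of all orders.

**Lemma A.1.** *Every $a\in\mathcal T$ can be written as*
$$a=a_0+a_1\xi_d+(\xi_d^2-r)q,\qquad q=-a_1\frac{\xi_d}{1+\xi_d^2}+q' .$$
*Here $a_0,a_1$ are independent of $\xi_d$ and rapidly decreasing in $\xi'$ with all derivatives, and $\langle\xi_d\rangle q'\in\mathcal T$. The decomposition is linear and continuous, and it preserves real symbols. Moreover, $|a_1|\le C\sup(|a|+|\partial_{\xi_d}a|)$, with an absolute constant $C$.*

*Proof.* Choose a compactly supported cutoff $\beta(\xi_d)$ that equals $1$ on $[-3,3]$. Splitting into even and odd parts, write
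$$\beta a=a^e(\xi_d^2)+\xi_d\,a^o(\xi_d^2),$$
with $(z,\xi')$ as parameters. By Whitney's lemma on even functions, $a^e(s)$ and $a^o(s)$ are smooth for $s\ge0$ and depend continuously on $a$. Also $|a^o|\le\sup|\partial_{\xi_d}(\beta a)|$.

Extend both functions to $s<0$ by Seeley's operator [Se], which is linear, real, and bounded on every $C^k$. Set $a_0=a^e(r)$ and $a_1=a^o(r)$. For $|\xi_d|\le3$,
$$q=\int_0^1(\partial_sa^e+\xi_d\,\partial_sa^o)\big(r+t(\xi_d^2-r)\big)\,dt .$$
For $|\xi_d|\ge2$, we have $\xi_d^2-r\ge\frac34\xi_d^2$, and $q=(a-a_0-a_1\xi_d)/(\xi_d^2-r)$. The stated bounds follow from these two formulas. ∎

**Lemma A.2.** *Fix $D$ and $N$. Consider a billiard trajectory on $[0,T']$ with interior endpoints. Suppose it meets $\partial D$ only in finitely many transversal reflections, with grazing angles $\vartheta_i$. Then there is a sequence of solutions of energy one, with data above $N$, such that*
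$$\lim\int_0^{T'}\!\!\int_{\partial D}|\nabla u|^2\,d\sigma\,dt\simeq\sum_i\sin\vartheta_i .$$
*The comparison constants depend only on $A$, and an empty sum is zero.*

*Proof.* Ralston's construction [Ra] gives reflected Gaussian beams concentrated on the trajectory. They satisfy the equation and the boundary condition to arbitrarily high order in the frequency. The energy estimate and the Rellich identity in the fixed domain $D$ correct them to exact solutions, without changing the limiting boundary integral.

The normalized data converge weakly to zero. Their projections onto the finitely many eigenfunctions below $N$ therefore converge strongly to zero and may be removed. The remaining data can be approximated by finite combinations of eigenfunctions.

Let $\partial_n$ be the unit normal derivative for $A^{-1}$. At the $i$th reflection, to leading order,
$$\partial_nu=2\partial_nu^{\rm in},\qquad|\partial_nu^{\rm in}|=\sin\vartheta_i\,|\partial_tu^{\rm in}| .$$
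The energy flux of the incident beam through the boundary tends to one. Hence this reflection contributes $4\sin\vartheta_i+o(1)$ to $\iint|\partial_nu|^2(\nu\cdot A\nu)^{1/2}\,d\sigma\,dt$. Summing over the reflections proves the lemma. ∎
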